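\documentclass{amsart}
\usepackage{amssymb, enumerate}
\usepackage{hyperref}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\title[Noetherian families of Hecke eigensystems]{Noetherian families of Hecke eigensystems for arbitrary reductive groups}
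\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any connected reductive group over a number field and any prime $p$, we show that the systems of Hecke eigenvalues in rational completed cohomology of fixed tame level are exactly the specialisations of finitely many Noetherian $p$-adic analytic families. These include all cohomological eigensystems, with no condition at $p$. The eigenspaces vary flatly on dense open subsets of the families, and their Gelfand--Kirillov dimensions are related to the dimensions of the families by an exact formula. For a group compact at infinity, every automorphic representation lies in a non-constant family. The proof uses no Galois representations. It rests on a flattening theorem for modules over Iwasawa algebras with coefficients.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

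Let $\GG$ be a connected reductive group over a number field $F$, let $\p$ be a prime of $F$ above $p$, and put $G = \GG(F_\p)$. One expects the Hecke eigenvalues of the cohomological automorphic representations $\pi$ of $\GG$, of fixed level away from $\p$, to be values of analytic functions on a finite-dimensional $p$-adic space. There are two established ways of producing such a space.

The first is the theory of eigenvarieties, which goes back to Coleman and Mazur \cite{CM}. Emerton \cite{Em06} obtains eigenvarieties by applying a Jacquet functor for a Borel subgroup to completed cohomology, and Hill and Loeffler \cite{HL} extend this to any parabolic subgroup $P \subseteq G$. Related constructions are given in \cite{Ur, Han, BW, BD}. The space of \cite{HL} is designed to interpolate those $\pi$ with $J_P(\pi_\p) \neq 0$, and it is shown to do so when a certain edge map is an isomorphism. Its dimension is at most that of the centre of a Levi factor of $P$. So when $G$ is semisimple and $\pi_\p$ is supercuspidal, the method gives only isolated points.

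The second way needs no condition at $\p$, but it needs Galois representations. When these are available, the big Hecke algebra $\mathbb{T}$ of completed cohomology is controlled by pseudodeformation rings, which are Noetherian, and one can form its rigid generic fibre; see \cite{Ch, Sc, GN, IM}. Emerton conjectures that the local factors of $\mathbb{T}$ are Noetherian for every $\GG$ \cite[\S 3.1]{Em14}. However, $\mathbb{T}$ is defined as the closure of an algebra with infinitely many generators, and the known analytic relations between them come from the Galois group. For groups of type $E_8$, or for $\mathrm{GL}_2$ over a general number field, no Galois representations are available. For definite groups there are general results on congruences with supercuspidal forms \cite{EP, FS}, but these do not supply a finite-dimensional parameter space.

\subsection{Statement of the main result}

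In this paper we construct such a parameter space for every $\GG$ and every $\p$.

Fix a tame level $K^{(\p)}$, and let $V^i = \tilde H^i(K^{(\p)}) \otimes \Qp$ be the completed cohomology in degree $i$. It is an admissible Banach representation of $G$, with commuting actions of a commutative spherical Hecke algebra $\HH^{\rm sph}$ and a ramified Hecke algebra $\HH^{\rm ram}$. We write $\dim V$ for the Gelfand--Kirillov dimension of an admissible representation $V$. It is at most the dimension $d$ of $G$ over $\Qp$.

A ring is called {\it special} if it is a quotient of some $\Zp\langle X_1, \dots, X_a\rangle[[Y_1, \dots, Y_b]]$. Such a ring is Noetherian, and has a rigid-analytic generic fibre.

\begin{theorem*}[Theorem \ref{thm:main}]
For each $i$ there are finitely many $p$-torsion-free special domains $R_j$, with generic fibres $\XX_j$, together with homomorphisms $a_j: \HH^{\rm sph} \to R_j$, nonzero elements $c_j \in R_j$, and flat $R_j$-modules $\MM_j$ with commuting actions of $G$ and $\HH^{\rm ram}$, having the following properties.
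\begin{enumerate}
\item A character $\lambda: \HH^{\rm sph} \to \Qpbar$ has an eigenvector in $V^i \otimes \Qpbar$ if and only if it is the specialisation of some $a_j$ at a point $y$ of $\XX_j$. The point may be chosen with $c_j(y) \neq 0$.
\item On the locus $c_j \neq 0$, distinct points give distinct characters, the fibre of $\MM_j$ is the dual of the eigenspace, and the eigenspace has constant Gelfand--Kirillov dimension $f_j$.
\item We have $\max_j (\dim \XX_j + f_j) = \dim V^i$. If the dual of $V^i$ is pure, every $\lambda$ as in (1) comes from an $\XX_j$ which attains the maximum.
\end{enumerate}
\end{theorem*}

Thus finitely many analytic parameters account for all the Hecke operators at once. Classical eigensystems are included with no hypothesis on the edge map.

\begin{corollary*}[Corollary \ref{cor:classical}]
Every cohomological eigensystem of tame level $K^{(\p)}$, of any weight and any level at $\p$, comes from one of the spaces $\XX_j$ (for some $i$). If $\mathcal{C}$ is any set of such eigensystems, then all but finitely many members of $\mathcal{C}$ lie in positive-dimensional families $\Spec R$ in which $\mathcal{C}$ is Zariski dense.
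\end{corollary*}

For example, $\mathcal{C}$ might consist of the eigensystems of those $\pi$ with a given supercuspidal type at $\p$. For definite groups we can deform every eigensystem.

\begin{theorem*}[Theorem \ref{thm:definite}]
Suppose $\GG \neq 1$ and $\GG(F \otimes \mathbb{R})$ is compact. Then every eigensystem in $V^0$, and in particular every cohomological eigensystem, comes from an $\XX_j$ with $\dim \XX_j = d - f_j \geq 1$.
\end{theorem*}

We also show that the reduced big Hecke algebra of $V^i$ is a closed subring of a Noetherian ring (corollary \ref{cor:embedding}), and that the generating series counting eigensystems modulo $p^m$ is rational (corollary \ref{cor:poincare}). We do not prove that $\mathbb{T}$ itself is Noetherian, so Emerton's conjecture remains open. What we obtain for all groups is the parametrisation of eigensystems that it predicts.

The main tool is a flattening theorem (theorem \ref{thm:flattening}). We regard the dual of $V^i$ as a family of Iwasawa modules over a polydisc, and try to divide by its relations. Whenever the division fails to give a flat quotient, we blow up the obstruction, and this produces a relation with a new leading monomial. Dickson's lemma makes the process stop.

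In the commutative setting these ideas are classical. Flattening by blowing up is due to Raynaud--Gruson \cite{RG} and Hironaka--Lejeune-Jalabert--Teissier \cite{HLT}; see \cite{Sch, Du} for non-archimedean work. We use Hironaka division in the manner of \cite{BM}. The device of dividing by a dominant coefficient, with variables on both closed and open discs, comes from $p$-adic subanalytic geometry \cite{DD, Li}. The link between Gelfand--Kirillov dimension and flatness of completed homology was developed by Gee and Newton \cite{GN}, over a Noetherian base given by Galois deformation theory. Noetherianity of the Iwasawa algebra is also used by Truong \cite{Tr} to study mod $p$ Hecke algebras of abstract $p$-adic automorphic forms.

\section{Preliminaries}

\subsection{Notation and definitions}

The letter $E$ denotes a finite extension of $\Qp$ inside $\Qpbar$, with ring of integers $\OO_E$ and uniformiser $\varpi$. We enlarge $E$ when necessary.

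We give a special ring its $(p, Y_1, \dots, Y_b)$-adic topology. Equivalently, a special ring is a Noetherian $\Zp$-algebra $R$, complete for an ideal $I \ni p$ such that $R/I$ is finitely generated over $\mathbb{F}_p$ \cite[\S 1]{Be}. We write $I_R$ for the ideal of topologically nilpotent elements. The completion of a finitely generated $R$-algebra along an ideal containing $I_R$ is again special.

A {\it point} of $R$ is a continuous $\Zp$-algebra homomorphism $y: R \to \OO_E$, and $\q_y$ denotes its kernel. The ring $R[1/p]$ is Jacobson. Its maximal ideals are the $\q_y[1/p]$, and they correspond to the points of the rigid generic fibre \cite[\S 7.1]{dJ}. If $R$ is a $p$-torsion-free domain, these ideals all have the same height $\delta(R)$, which is the dimension of the generic fibre, and an element of $R$ killed by every point is zero.

We call a group $H$ {\it small} if it is a uniform pro-$p$ group with $[H,H] \subseteq H^{p^2}$. Every $p$-adic analytic group has arbitrarily small open subgroups of this kind, and if $H$ is small then so is $H \times \Zp$. Let $H$ be small of dimension $d$, with minimal generators $h_1, \dots, h_d$. Put $\Lambda = \Zp[[H]]$, $\Lambda_E = E \otimes \Lambda$, $b_i = h_i - 1$ and $b^\alpha = b_1^{\alpha_1} \cdots b_d^{\alpha_d}$. Then $\Lambda = \prod_\alpha \Zp b^\alpha$ is Noetherian, and its graded ring for the maximal ideal is the polynomial ring over $\mathbb{F}_p$ on the symbols of $p, b_1, \dots, b_d$ (see \cite{La}, \cite[\S 3]{Ve}). In particular
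\begin{equation}\label{eq:product}
 b^\alpha b^\beta = b^{\alpha + \beta} + \sum_\gamma c_{\alpha\beta\gamma}\, b^\gamma, \qquad v_p(c_{\alpha\beta\gamma}) + |\gamma| > |\alpha| + |\beta|.
\end{equation}
For special $R$, this formula defines the multiplication on the completed tensor product $R[[H]] = \prod_\alpha R\, b^\alpha$, which carries the product topology.

Continuous duality is an anti-equivalence between admissible Banach representations of $H$ over $E$ and finitely generated $\Lambda_E$-modules \cite{ST}. Let $N$ be such a module, and $N^\circ$ a finitely generated $\OO_E[[H]]$-lattice in it. Then $\dim N$ is the degree of the Hilbert--Samuel polynomial of $N^\circ/\varpi$, with $\dim 0 = -\infty$. This is the Gelfand--Kirillov dimension of the dual representation, and it is unchanged by finite extension or restriction of scalars. We say $N \neq 0$ is {\it pure} if all its nonzero submodules have the same dimension.

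Put $D^q N = \Ext^q_{\Lambda_E}(N, \Lambda_E)$. The ring $\Lambda_E$ is Auslander regular, and we use the following standard facts (\cite{Bj}, \cite{Ve}, \cite[Appendix A]{GN}).

\begin{enumerate}[(D1)]
\item The least $q$ with $D^q N \neq 0$ is $d - \dim N$. The dimension of an extension is the maximum of the dimensions of its two terms.
\item The cokernel of an injective endomorphism of $N \neq 0$ has dimension less than $\dim N$.
\item $N \neq 0$ is pure of dimension $d - q_0$ if and only if $D^q D^q N = 0$ for all $q \neq q_0$. In that case there is a functorial injection $N \hookrightarrow D^{q_0} D^{q_0} N$.
\end{enumerate}

\subsection{Eigenvalues and eigensystems}\label{ssect:eigen}

\begin{lemma}\label{lem:eigen}
Let $u$ be an endomorphism of a finitely generated $\Lambda_E$-module $N \neq 0$.
\begin{enumerate}[(i)]
\item After enlarging $E$, there is $\xi \in E$ such that $u - \xi$ is not surjective.
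\item If $u$ is injective and not surjective, then $u - \varepsilon$ is not surjective for any sufficiently small $\varepsilon \in E$.
\item If $u$ is as in (ii) and $N$ is pure, then $\dim N/uN = \dim N - 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Scale $u$ so that $uN^\circ \subseteq p^2 N^\circ$, and let $1 \in \Zp$ act by $1 + u$. Then $N$ is finitely generated over $E \otimes \Zp[[H \times \Zp]]$, so it has a simple quotient. By a theorem of Dospinescu and Schraen \cite{DS}, which builds on \cite{AW}, every endomorphism of a topologically irreducible admissible Banach representation is algebraic over $E$. So some nonzero polynomial in $u$ kills this quotient, and one of its linear factors is not surjective on $N$.

(ii) Give $N$ the complete norm with unit ball $N^\circ$, and scale $u$ to preserve $N^\circ$. The $p$-power torsion of $N^\circ/uN^\circ$ has bounded exponent, so there is $\kappa > 0$ with $\|un\| \geq \kappa \|n\|$ for all $n$. The same bound holds for $u - \varepsilon$ when $|\varepsilon| < \kappa$. If $u - \varepsilon$ were surjective, its inverse would have norm at most $\kappa^{-1}$, and $u = (u - \varepsilon)(1 + \varepsilon (u - \varepsilon)^{-1})$ would be invertible.

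(iii) Put $q = d - \dim N$. By (D2) it is enough to rule out $\dim N/uN \leq \dim N - 2$. In that case $D^q$ and $D^{q+1}$ vanish on $N/uN$. So $u$ is bijective on $D^q N$, and hence on the Noetherian module $D^q D^q N \supseteq N$. The increasing chain $u^{-n} N$ stabilises, which gives $uN = N$, a contradiction.
\end{proof}

If $N$ has commuting endomorphisms $t_1, \dots, t_k$ and $z \in E^k$, we put $N_z = N / \sum_i (t_i - z_i) N$. Letting $E$ vary, we obtain a set
\[ \Sigma(N) = \{ z \in \Qpbar^{\,k} : N_z \neq 0 \}. \]

Now let $M$ be a finitely generated, $p$-torsion-free $\Lambda$-module, and $T$ any commutative $\Zp$-algebra acting $\Lambda$-linearly on $M$. Write $M_E = E \otimes M$, and define $M_z$, $\Sigma(M)$ and $\dim M$ using $M_E$. An {\it eigensystem} of $M$ is a $\Zp$-algebra homomorphism $\lambda: T \to E$ such that $M_\lambda = M_E / \sum_{t \in T} (t - \lambda(t)) M_E$ is nonzero. It takes values in $\OO_E$, since $T$ preserves a lattice. Our first step is to choose coordinates.

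\begin{lemma}\label{lem:coordinates}
There are $t_1, \dots, t_k \in T$ such that $T$ acts by scalars on $M_z$ for every $z$.
\end{lemma}

\begin{proof}
The module $M \mathbin{\widehat\otimes} M$ is Noetherian over $\Zp[[H \times H]]$. So the sum of the images of the operators $t \otimes 1 - 1 \otimes t$, for $t \in T$, equals the sum over a finite set $t_1, \dots, t_k$. Let $v, v'$ be continuous functionals on $M_z$. Then $v \otimes v'$ kills this sum, so $(v \circ t) \otimes v' = v \otimes (v' \circ t)$ for all $t \in T$. Fixing $v' \neq 0$, we see that $t$ is a scalar on the dual of $M_z$.
\end{proof}

We fix such $t_1, \dots, t_k$. The map $\lambda \mapsto z = (\lambda(t_i))$ identifies the set of eigensystems with $\Sigma(M)$, and $M_\lambda = M_z$. So far $\Sigma(M)$ is only a set, and the other elements of $T$ are only functions on it. The next two sections give them an analytic structure.

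\section{Flattening of Iwasawa modules}

\subsection{Division}

Let $R$ be special and let $e_1, \dots, e_s$ be the standard basis of $R[[H]]^s$. A {\it monomial} is an element $\mu = b^\alpha e_l$. Its degree is $|\mu| = |\alpha|$, and we write $\beta + \mu$ for $b^{\beta + \alpha} e_l$. We order the set $\Omega$ of monomials first by degree, then by $l$, then lexicographically in $\alpha$. Each monomial has finitely many predecessors, and $\mu \mapsto \beta + \mu$ preserves the order. For $B \subseteq \Omega$ we write $R^B = \prod_{\mu \in B} R\mu$, so that $R[[H]]^s = R^\Omega$.

\begin{definition}
An element $g \in R[[H]]^s$ is {\bf monic} with leading monomial $\mu$ if its coefficient at $\mu$ is $1$ and its coefficients at all smaller monomials lie in $I_R$. The {\bf staircase} of a finite list of monic elements, with leading monomials $\mu_1, \dots, \mu_m$, is $\Delta = \bigcup_l (\mathbb{N}^d + \mu_l)$.
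\end{definition}

A continuous homomorphism of special rings sends monic elements to monic elements, and preserves leading monomials. By Dickson's lemma, every increasing chain of staircases stabilises.

\begin{proposition}\label{prop:division}
Let $g_1, \dots, g_m$ be monic with staircase $\Delta$, and let $B = \Omega \smallsetminus \Delta$. There is an $R$-linear topological automorphism $\Phi$ of $R^\Omega$ which is the identity on $R^B$ and maps $R^\Delta$ into $\sum_l R[[H]] g_l$. Its formation commutes with continuous change of the ring $R$, and $\Phi(\mu)$ is monic with leading monomial $\mu$ for each $\mu \in \Omega$.
\end{proposition}

\begin{proof}
By \eqref{eq:product}, $b^\beta b^\alpha$ is congruent modulo $p$ to $b^{\beta + \alpha}$ plus terms of higher degree. Hence $b^\beta g_l$ is monic with leading monomial $\beta + \mu_l$. Put $\Phi(\mu) = \mu$ for $\mu \in B$. For $\mu \in \Delta$, choose an expression $\mu = \beta + \mu_l$ and put $\Phi(\mu) = b^\beta g_l$.

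By \eqref{eq:product} again, the coefficient of $\nu$ in $b^\beta g_l$ is divisible by $p^{|\beta| - |\nu|}$ when $|\beta| \geq |\nu|$. So $\Phi$ extends to a continuous endomorphism of $R^\Omega$. Collecting the terms belonging to each $l$ shows that $\Phi(R^\Delta) \subseteq \sum_l R[[H]] g_l$.

Write $\Phi = U + \Psi$, where $U(\mu)$ consists of the terms of $\Phi(\mu)$ at monomials $\geq \mu$. Then $U$ is unitriangular, so it has a continuous inverse. The continuous map $\Psi$ takes values in $I_R R^\Omega$. Hence $\sum_{n \geq 0} (-U^{-1}\Psi)^n U^{-1}$ converges uniformly to a continuous inverse of $\Phi$.
\end{proof}

It follows that any left submodule $J \subseteq R[[H]]^s$ containing the $g_l$ satisfies
\begin{equation}\label{eq:remainder}
 J = \Phi(R^\Delta) \oplus (J \cap R^B).
\end{equation}
We say $J$ is {\it standard} if the $g_l \in J$ can be chosen so that $J \cap R^B = 0$. The quotient $\MM = R[[H]]^s / J$ is then topologically isomorphic to $R^B$. In particular it is flat over the Noetherian ring $R$. For a point $y$ we put $\MM_y = \MM \otimes_{R, y} E$.

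\begin{lemma}\label{lem:standard}
Suppose $J$ is standard, and let $R \to R'$ be a quotient map or a point. Then the $R'$-span of the image of $J$ is a standard submodule of $R'[[H]]^s$, with quotient $\MM \otimes_R R' \cong (R')^B$. Moreover $\dim \MM_y$ is independent of the point $y$.
\end{lemma}

\begin{proof}
Since $R'$ is a finitely presented $R$-module, tensoring with it commutes with products. So the first claim follows by base change from $R^\Omega = \Phi(R^\Delta) \oplus R^B$. Over $\OO_E/\varpi$ the map $\Phi$ is unitriangular, so it preserves the filtration by degree. The Hilbert--Samuel function of $\MM \otimes_R \OO_E/\varpi$ is therefore $n \mapsto \#\{\mu \in B : |\mu| < n\}$.
\end{proof}

\subsection{The flattening theorem}

\begin{definition}
Let $R \to R'$ be a continuous homomorphism of special rings, and $c \in R'$. A point $y$ of $R'$ is {\bf good} if $y(c) \neq 0$. We say $(R', c)$ is a {\bf chart} of $R$ if distinct good points have distinct restrictions to $R$, and $R[1/p] \to (R'/\q_y^2)[1/p]$ is surjective for each good point $y$.
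\end{definition}

If $(R', c)$ is a chart of $R$ and $(R'', c')$ is a chart of $R'$, then $(R'', cc')$ is a chart of $R$. A quotient of $R$, with $c = 1$, is a chart.

\begin{theorem}\label{thm:flattening}
Let $R$ be special and $J \subseteq R[[H]]^s$ a left submodule. There are finitely many charts $(R_j, c_j)$ of $R$, and standard submodules $J_j \subseteq R_j[[H]]^s$ containing the image of $J$, such that:
\begin{enumerate}[(i)]
\item for each good point $y: R_j \to \OO_E$, the sets $y(J)$ and $y(J_j)$ have the same $E$-span in $\Lambda_E^s$;
\item each point $R \to \OO_E$ extends to a good point $R_j \to \OO_E$ for some $j$.
\end{enumerate}
\end{theorem}

\begin{proof}
We show, by Noetherian induction on the staircase $\Delta$, that the theorem holds for all pairs $(R, J)$ such that $J$ contains a list of monic elements with staircase $\Delta$. The case $\Delta = \emptyset$ is the full statement. So let $g_1, \dots, g_m \in J$ have staircase $\Delta$, with complement $B$, and assume the result for all strictly larger staircases.

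Let $\mathfrak{a} \subseteq R$ be the ideal generated by all coefficients of all elements of $J \cap R^B$. By \eqref{eq:remainder}, the image of $J$ in $(R/\mathfrak{a})[[H]]^s$ is standard. So the chart $(R/\mathfrak{a}, 1)$ deals with the points which kill $\mathfrak{a}$.

Since $R$ is Noetherian, $\mathfrak{a}$ is generated by finitely many of these coefficients. Let $c$ be one of the chosen generators, say the coefficient of $r \in J \cap R^B$ at the monomial $\nu_0 \in B$. Let $A = R[\mathfrak{a}/c] \subseteq R[1/c]$, a finitely generated $R$-algebra. Over $A$ we can write
\[ r = c \sum_{\mu \in B} r_\mu\, \mu, \qquad r_\mu \in A, \quad r_{\nu_0} = 1. \]
For each of the finitely many $\nu \in B$ with $\nu \leq \nu_0$, let $R_{c,\nu}$ be the completion of $A[1/r_\nu]$ along the ideal generated by $I_R$ and the $r_\mu$ with $\mu < \nu$. This is a special ring, and
\[ g = r_\nu^{-1} \sum_{\mu \in B} r_\mu\, \mu \in R_{c,\nu}[[H]]^s \]
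is monic with leading monomial $\nu \notin \Delta$. No convergence has to be checked here, because $R_{c,\nu}[[H]]^s$ is the full product. Let $J_{c,\nu}$ be the submodule generated by $g$ and the image of $J$. We verify three things.

First, $(R_{c,\nu}, c)$ is a chart of $R$. A good point $y$ is determined on $A[1/r_\nu]$, and hence on its completion, by its restriction to $R$. The ring $R_{c,\nu}/\q_y^2$ is a finite $\Zp$-module with its $p$-adic topology, so the dense image of $A[1/r_\nu]$ in it is everything. The image of $R[1/p]$ in $(R_{c,\nu}/\q_y^2)[1/p]$ is a finite-dimensional subalgebra, so it contains the inverse of each of its elements which is invertible in the larger algebra. It therefore contains $1/c$, then the image of $A$, and then $1/r_\nu$. This proves surjectivity.

Secondly, at a good point $y$ we have $y(g) = y(c r_\nu)^{-1} y(r)$. So $y(J_{c,\nu})$ and $y(J)$ have the same $E$-span.

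Thirdly, each point $y: R \to \OO_E$ with $y(\mathfrak{a}) \neq 0$ extends to a good point of some $R_{c,\nu}$. Choose the generator $c$ with $|y(c)|$ maximal. Then $y$ extends to $A \to \OO_E$. Let $\nu$ be the least monomial such that $y(r_\nu)$ is a unit; it satisfies $\nu \leq \nu_0$. Then $y$ extends to $A[1/r_\nu]$, and sends $I_R$ and the $r_\mu$ with $\mu < \nu$ into $\varpi\OO_E$. So it extends to $R_{c,\nu}$.

The module $J_{c,\nu}$ contains the monic elements $g_1, \dots, g_m, g$, whose staircase strictly contains $\Delta$. Hence the induction hypothesis applies to each of the finitely many pairs $(R_{c,\nu}, J_{c,\nu})$. Composing the resulting charts with $(R_{c,\nu}, c)$, and adding the chart $(R/\mathfrak{a}, 1)$, gives the theorem for $(R, J)$.
\end{proof}

\section{Families of eigensystems}

\subsection{Construction}

We return to the module $M$, the algebra $T$ and the elements $t_1, \dots, t_k$ of \S \ref{ssect:eigen}. Fix a surjection $\Lambda^s \to M$, with kernel $J_M$, and write $m_\mu \in M$ for the image of a monomial $\mu$. Put $R_0 = \Zp\langle z_1, \dots, z_k\rangle$.

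\begin{definition}\label{def:family}
A {\bf family} for $M$ consists of a chart $(R, c)$ of $R_0$, with $R$ a $p$-torsion-free domain and $c \neq 0$; a $\Zp$-algebra homomorphism $a: T \to R$ with $a(t_i) = z_i$; and a nonzero quotient $\MM$ of $R[[H]]^s$ by a standard submodule containing $J_M$. We require the induced map $\iota: M \to \MM$ to satisfy $\iota(tm) = a(t)\iota(m)$, and to give an isomorphism $M_{y \circ a} \to \MM_y$ for each good point $y$.
\end{definition}

For any point $y$ of a family, good or not, $\MM_y$ is a nonzero quotient of $M_{y \circ a}$. So $y \circ a$ is an eigensystem, and we say that it {\it lies on} the family. We write $f(\MM)$ for the common dimension of the modules $\MM_y$, and call $\delta(R)$ the dimension of the family. By lemma \ref{lem:standard}, the quotient of a family by a prime of $R$ not containing $pc$ is again a family.

\begin{theorem}\label{thm:families}
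There are finitely many families $(R_j, c_j, a_j, \MM_j)$ for $M$ such that every eigensystem $T \to \OO_E$ is $y \circ a_j$ for some $j$ and some good point $y: R_j \to \OO_E$.
\end{theorem}

\begin{proof}
Choose $\tau_{il} \in \Lambda^s$ lifting $t_i m_{e_l}$, and let $J \subseteq R_0[[H]]^s$ be generated by $J_M$ and the elements $\tau_{il} - z_i e_l$. For a point $y$ of $R_0$, the quotient of $\Lambda_E^s$ by the span of $y(J)$ is $M_{y(z)}$.

Apply theorem \ref{thm:flattening} to $J$. Replace each $R_j$ by its quotients by the minimal primes not containing $pc_j$; this loses no good points. Then discard the charts for which $R_j[[H]]^s/J_j$ is zero. By part (i) of that theorem, their good points do not lie over $\Sigma(M)$. By part (ii), every element of $\Sigma(M)$ comes from a good point of a remaining chart.

Let $(R, c)$ be a remaining chart, with quotient module $\MM \cong R^B$, where $B \neq \emptyset$. We must construct $a$. For every point $y$, the module $\MM_y$ is a nonzero quotient of $M_{y(z)}$, with equality if $y$ is good. By lemma \ref{lem:coordinates}, $T$ acts on $M_{y(z)}$ through a character $\lambda_y$. Thus
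\begin{equation}\label{eq:scalar}
 \iota(tm) = \lambda_y(t)\, \iota(m) \quad \text{in } \MM_y, \text{ for all } t \in T \text{ and } m \in M.
\end{equation}
Choose $\mu \in B$, and define $a(t) \in R$ to be the $\mu$-coordinate of $\iota(t m_\mu) \in R^B$. Since $\iota(m_\mu) = \mu$, equation \eqref{eq:scalar} gives $y(a(t)) = \lambda_y(t)$ for every $y$. Points separate the elements of $R$, so $a$ is a $\Zp$-algebra homomorphism with $a(t_i) = z_i$. For the same reason, \eqref{eq:scalar} implies $\iota(tm) = a(t)\iota(m)$ in $R^B$.
\end{proof}

We fix such a list of families from now on. Although the construction used only the group $H$, it respects all other symmetries of $M$.

\begin{proposition}\label{prop:symmetry}
Let $\phi$ be a continuous $\Zp$-linear endomorphism of $M$ commuting with $T$. For any family, there is a unique continuous $R$-linear endomorphism $\tilde\phi$ of $\MM$ with $\tilde\phi \circ \iota = \iota \circ \phi$.
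\end{proposition}

\begin{proof}
The only candidate is $\tilde\phi(\sum_{\mu \in B} r_\mu \mu) = \sum_{\mu \in B} r_\mu \iota(\phi(m_\mu))$. This converges and is continuous, because $m_\mu \to 0$ and $\iota$ is continuous.

Let $y$ be a good point. The surjection $\OO_E \otimes M \to \OO_E^B$ has the same kernel as $\OO_E \otimes M \to M_{y \circ a}$, and this kernel is stable under $\phi$. So $\phi$ induces a continuous endomorphism of $\OO_E^B$. It agrees with the specialisation of $\tilde\phi$ on each $\mu \in B$, and hence everywhere. Thus the coordinates of $\tilde\phi(\iota(m)) - \iota(\phi(m))$ vanish at all good points. Their products with $c$ vanish at all points, so they are zero.
\end{proof}

\begin{lemma}\label{lem:closed}
The eigensystems lying on a given family form a closed subset of $\Qpbar^{\,k}$.
\end{lemma}

\begin{proof}
Let $x \in \OO_E^k$. If the elements $z_i - x_i$ generate a proper ideal of $E \otimes R$, then a maximal ideal containing them gives a point $y$ with $y(z) = x$. Otherwise some power $p^n$ lies in the ideal they generate in $\OO_E \otimes R$. Then $\max_i |y(z_i) - x_i| \geq |p^n|$ for every point $y$, so $x$ is not in the closure.
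\end{proof}

\subsection{First consequences}

\begin{corollary}\label{cor:dense}
Any set $\mathcal{C}$ of eigensystems lies on the union of finitely many families, in each of which the good points with eigensystem in $\mathcal{C}$ are Zariski dense in $\Spec R$. All but finitely many members of $\mathcal{C}$ lie on those of positive dimension.
\end{corollary}

\begin{proof}
In each $\Spec R_j$, take the irreducible components of the closure of the set of $\q_y$ with $y$ good and $y \circ a_j \in \mathcal{C}$. These give the required families. A family of dimension zero has only finitely many points.
\end{proof}

\begin{corollary}\label{cor:embedding}
Let $\mathbb{T}$ be the closure of the image of $T$ in $\End_\Lambda(M)$. Then the reduced quotient of $\mathbb{T}$ is isomorphic to a closed subring of a finite product of special domains.
\end{corollary}

\begin{proof}
Apply theorem \ref{thm:families} with $T = \mathbb{T}$. The formula defining $a_j$ shows that it is continuous, and $\mathbb{T}$ is compact. So it suffices to show that if $t$ is not nilpotent, then $\lambda(t) \neq 0$ for some eigensystem $\lambda$.

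The quotient $N$ of $M_E$ by its $t$-power torsion is nonzero, and $t$ is injective on it. By lemma \ref{lem:eigen}(i) and (ii), there is $\xi \neq 0$ with $N/(t - \xi)N \neq 0$. Applying lemma \ref{lem:eigen}(i) to $t_1, \dots, t_k$ in turn, we get a nonzero quotient of this module which is also a quotient of some $M_z$. The corresponding eigensystem sends $t$ to $\xi$.
\end{proof}

\begin{remark}
In this generality $\mathbb{T}$ need not be Noetherian. For $H = \Zp^2$ and $M = \Lambda$, the ring $\mathbb{T} = \Zp + b_1 \Lambda$ is a counterexample.
\end{remark}

\begin{corollary}\label{cor:poincare}
Fix $E$, and let $n_m$ be the number of distinct reductions modulo $p^m$ of eigensystems $T \to \OO_E$. Then $\sum_m n_m X^m$ is a rational function of $X$.
\end{corollary}

\begin{proof}
In the Noetherian ring $R_j \mathbin{\widehat\otimes} R_{j'}$, the ideal generated by all $a_j(t) \otimes 1 - 1 \otimes a_{j'}(t)$ is generated by finitely many of them. So there are $u_1, \dots, u_r \in T$ such that, for every $m$, two eigensystems are congruent modulo $p^m$ as soon as their values on the $u_i$ are.

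Substituting $Y_i = \varpi Y_i'$ in a presentation of $R_j$ identifies its $\OO_E$-points with the zeros of finitely many restricted power series. So, by theorem \ref{thm:families}, the tuples $(\lambda(u_i))$ form a subanalytic subset of $\OO_E^r \cong \Zp^{r[E:\Qp]}$. Denef and van den Dries \cite{DD} prove that the series counting the reductions modulo $p^m$ of any subanalytic subset of $\Zp^n$ is rational.
\end{proof}

\section{The dimension formula}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
Every family satisfies $\delta(R) + f(\MM) \leq \dim M$.
\end{proposition}

\begin{proof}
Choose a good point $y$, and put $\delta = \delta(R)$. Since $(R, c)$ is a chart and polynomials are dense in $R_0$, the map $T[1/p] \to (R/\q_y^2)[1/p]$ is surjective. By Nakayama's lemma, the maximal ideal of the $\delta$-dimensional local ring $R_{\q_y}$ is generated by elements of $a(T)$. Cutting by one such element at a time, we find primes
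\[ 0 = \q_0 \subset \q_1 \subset \dots \subset \q_\delta = \q_y \]
and elements $u_n \in T$ with $a(u_n) \in \q_{n+1} \smallsetminus \q_n$.

Let $N_n$ be the image of $M[1/p]$ in $(\MM/\q_n \MM)[1/p] = (R/\q_n)^B[1/p]$. Then $u_n$ is injective on $N_n$ and kills its quotient $N_{n+1}$. Also $N_\delta$ spans $\MM_y$, so $\dim N_\delta \geq f(\MM)$. By (D2), $\dim M \geq \dim N_0 \geq \delta + f(\MM)$.
\end{proof}

\subsection{The lower bound}

For a nonempty subset $S \subseteq \Sigma(M)$, let $Z_j(S) \subseteq \Spec R_j[1/p]$ be the Zariski closure of the set of good points lying over $S$. Put $\delta(S) = \max_j \dim Z_j(S)$. By theorem \ref{thm:families}, $\delta(S) \geq 0$.

\begin{proposition}\label{prop:lower}
Let $H'$ be any small group. Let $N \neq 0$ be a finitely generated $E \otimes \Zp[[H']]$-module with commuting endomorphisms $t_1, \dots, t_k$, such that $\Sigma(N) \subseteq \Sigma(M)$. Then there is an integer $f \geq 0$ such that the set $S_f(N) = \{ z : \dim N_z \geq f \}$ is nonempty and $\delta(S_f(N)) \geq \dim N - f$.
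\end{proposition}

\begin{proof}
We use induction on $e = \dim N$. We may replace $N$ by its quotient by a submodule stable under the $t_i$, as long as the quotient has dimension $e$. Since $N$ is Noetherian, we may thus assume that all further proper quotients of this kind have smaller dimension.

The largest submodule of dimension less than $e$ is stable under the $t_i$, so it is zero, and $N$ is pure. If a polynomial in the $t_i$ has nonzero kernel on $N$, then its image has dimension less than $e$, so it is zero. Hence every such polynomial is injective or zero.

Suppose all the $t_i$ are algebraic over $E$. Then they generate a finite field extension $E'$ of $E$ inside $\End(N)$, and define a point $z \in (E')^k$. The surjection $E' \otimes_E N \to N$ factors through $N_z$. So $\dim N_z = e$, and we may take $f = e$. This covers the case $e = 0$, in which $N$ is finite-dimensional.

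Otherwise some $t_i$ is transcendental. Then $t_i - \xi$ is injective, after extension of scalars, for every $\xi \in \Qpbar$. By lemma \ref{lem:eigen}, there are infinitely many $\xi$ for which $Q_\xi = N/(t_i - \xi)N$ is nonzero of dimension $e - 1$. Apply the induction hypothesis to each $Q_\xi$. We find $f$ and $j$ such that, for infinitely many $\xi$, the closed set $Z_j(S_f(Q_\xi))$ is nonempty of dimension at least $e - 1 - f$.

These closed sets lie in $Z_j(S_f(N))$. The minimal polynomial of $\xi$ over $\Qp$, evaluated at $z_i$, vanishes on the one indexed by $\xi$. So infinitely many of them are pairwise disjoint. Since $Z_j(S_f(N))$ has finitely many irreducible components, its dimension is at least $e - f$.
\end{proof}

\subsection{Restriction to a disc}

To find a family through a given eigensystem, we restrict a module to a small disc around it. Let $\Lambda' = \Lambda[[w]] \cong \Zp[[H \times \Zp]]$, which is flat over $\Lambda$. For a finitely generated $\Lambda_E$-module $N$ with an endomorphism $u$, and an integer $m \geq 0$, put
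\[ N\{w\} = \Lambda'_E \otimes_{\Lambda_E} N = N^\circ[[w]][1/p], \qquad N^{(m)} = N\{w\} / (u - p^m w) N\{w\}. \]

\begin{lemma}\label{lem:disc}
If $N$ is pure of dimension $e$, then the $\Lambda'_E$-module $N^{(m)}$ is zero or pure of dimension $e$.
\end{lemma}

\begin{proof}
We claim that $u - p^m w$ is injective on $N\{w\}$, for any $N$ and $u$. If it kills $\sum_i n_i w^i$, then $u n_0 = 0$ and $u n_{i+1} = p^m n_i$. So each $n_i$ is killed by a power of $u$. Since $N$ is Noetherian, a single power $u^r$ kills them all, and $p^{mr} n_i = u^r n_{i+r} = 0$. This proves the claim.

By flatness, $D^q(N\{w\}) = (D^q N)\{w\}$, where the left side is formed over $\Lambda'_E$. Apply the claim to $N$ and to each $D^q N$. The long exact sequence gives $D^0(N^{(m)}) = 0$ and $D^{q+1}(N^{(m)}) = (D^q N)^{(m)}$. Repeating the argument, we get
\[ D^{q+1} D^{q+1} (N^{(m)}) = (D^q D^q N)^{(m)}. \]
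The result follows from (D3), since $H \times \Zp$ has dimension $d + 1$.
\end{proof}

\begin{theorem}\label{thm:dimension}
Suppose $M \neq 0$, and let $N$ be the quotient of $M_E$ by its largest submodule of dimension less than $\dim M$. Then $\Sigma(N)$ is nonempty, and every $x \in \Sigma(N)$ lies on one of the families of theorem \ref{thm:families} for which $\delta(R_j) + f(\MM_j) = \dim M$.
\end{theorem}

\begin{proof}
The module $N$ is pure of dimension $e = \dim M$. Repeated use of lemma \ref{lem:eigen}(i) shows that $\Sigma(N)$ is nonempty.

Fix $x \in \Sigma(N)$ and $m \geq 0$. Apply the construction above successively with $u = t_1 - x_1, \dots, t_k - x_k$. This gives a module $N'$ for the group $H \times \Zp^k$, on which the $t_i$ still act. Its fibre $N'_z$ is $N_z$ if $|z_i - x_i| < |p^m|$ for all $i$, and is zero otherwise. In the first case the new variables act by scalars in $\varpi\OO_E$, so the fibre has the same dimension for $H \times \Zp^k$ as for $H$. In particular $N' \neq 0$, and $\dim N' = e$ by lemma \ref{lem:disc}.

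Proposition \ref{prop:lower} gives $f$ and $j$ such that $Z_j(S_f(N'))$ is nonempty of dimension at least $e - f$. So $\delta(R_j) \geq e - f$. Moreover $R_j$ has a good point lying over some $z$ within distance $|p^m|$ of $x$, for which
\[ f(\MM_j) = \dim M_z \geq \dim N_z \geq f. \]
Together with proposition \ref{prop:upper}, this gives $\delta(R_j) + f(\MM_j) = e$.

There are only finitely many families, so one value of $j$ occurs for infinitely many $m$. By lemma \ref{lem:closed}, $x$ lies on that family.
\end{proof}

\section{Application to completed cohomology}

\subsection{Construction of the parameter spaces}

Let $F$, $\GG$, $\p$ and $G$ be as in the introduction. Fix an open compact subgroup $K^{(\p)} \subseteq \GG(\mathbb{A}_f^{(\p)})$, and a finite set of finite places, containing those above $p$, outside which $K^{(\p)}$ is a product of hyperspecial subgroups. Let $\HH^{\rm sph}$ be the $\Zp$-algebra of double cosets outside this set, and $\HH^{\rm ram}$ the $\Zp$-algebra of double cosets at the places in the set other than $\p$.

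We write $Y(K) = \GG(F) \backslash \GG(\mathbb{A}) / K K_\infty^\circ$, where $K_\infty^\circ$ is a maximal connected compact subgroup of $\GG(F \otimes \mathbb{R})$, and put
\[ \tilde H^i(K^{(\p)}) = \varprojlim_n \varinjlim_{K_\p} H^i(Y(K^{(\p)} K_\p), \mathbb{Z}/p^n), \qquad V^i = \tilde H^i(K^{(\p)}) \otimes \Qp. \]
By \cite[\S 2.2]{Em06}, $V^i$ is an admissible Banach representation of $G$. The image of $\tilde H^i(K^{(\p)})$ is a unit ball stable under $G$ and both Hecke algebras. Let $M^i$ be the $\Zp$-dual of this ball. For a small open subgroup $H \subseteq G$, it is a finitely generated, $p$-torsion-free $\Lambda$-module. Taking $T = \HH^{\rm sph}$, the module $M^i_\lambda$ is dual to the $\lambda$-eigenspace of $V^i \otimes E$.

\begin{theorem}\label{thm:main}
For each $i$ there are finitely many families $(R_j, c_j, a_j, \MM_j)$ for $M^i$, in which $\MM_j$ is $R_j$-flat and has commuting $R_j$-linear actions of $G$ and (on the right) of $\HH^{\rm ram}$, such that:
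\begin{enumerate}
\item The characters of $\HH^{\rm sph}$ with an eigenvector in $V^i \otimes \Qpbar$ are exactly the $y \circ a_j$, for $y$ a point of some $R_j$. Each of them comes from a good point.
\item Distinct good points $y$ of $R_j$ give distinct characters. At such a point, $(\MM_j)_y$ is equivariantly isomorphic to the dual of the eigenspace, and has dimension $f(\MM_j)$.
\item We have $\max_j (\delta(R_j) + f(\MM_j)) = \dim V^i$. If $M^i[1/p]$ is pure, every eigensystem lies on a family attaining the maximum.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (1) and (2) follow from theorem \ref{thm:families} and definition \ref{def:family}. The actions of $G$ and $\HH^{\rm ram}$ are supplied by proposition \ref{prop:symmetry}, whose uniqueness assertion shows that they respect sums and composition. Part (3) follows from proposition \ref{prop:upper} and theorem \ref{thm:dimension}.
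\end{proof}

\subsection{Classical points}

Let $W$ be an algebraic representation of $\GG$ over $E \supseteq F_\p$, with associated local system $\mathcal{V}_W$. A character $\lambda: \HH^{\rm sph} \to E$ is a {\it cohomological eigensystem} if it has an eigenvector in $H^n(Y(K^{(\p)} K_\p), \mathcal{V}_W)$ for some $n$, $W$ and $K_\p$. Replacing $\GG$ by its restriction of scalars to $\mathbb{Q}$ allows arbitrary weights at all embeddings of $F$, and arbitrary levels at all primes above $p$.

\begin{corollary}\label{cor:classical}
Every cohomological eigensystem lies on one of the families of theorem \ref{thm:main}, for some $i$. If $\mathcal{C}$ is any set of cohomological eigensystems, then all but finitely many members of $\mathcal{C}$ lie on positive-dimensional families in which $\mathcal{C}$ is Zariski dense.
\end{corollary}

\begin{proof}
Only finitely many $M^i$ are nonzero. By theorem \ref{thm:main} and corollary \ref{cor:dense}, it suffices to show that a cohomological $\lambda$ has $M^i_\lambda \neq 0$ for some $i$. Suppose not. Then there are $u_1, \dots, u_r \in E \otimes \HH^{\rm sph}$, killed by $\lambda$, with $M^i_E = \sum_l u_l M^i_E$ for all $i$. Let the polynomial ring $A$ in $r$ variables over $E$ act through the $u_l$, and let $\mathfrak{u}$ be the ideal generated by the variables.

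The Artin--Rees lemma holds for the centrally generated ideal $\mathfrak{u}$ of the Noetherian ring $A \otimes_E \Lambda_E$. So every subquotient $Q$ of a finite sum of copies of $M^i_E$ satisfies $Q = \mathfrak{u}Q$. The Koszul homology of $u_1, \dots, u_r$ on $M^i_E$ consists of such subquotients, and is killed by $\mathfrak{u}$. Hence it vanishes. By duality, the Koszul complex on $V^i \otimes E$ is exact.

Lazard's finite free resolution of $\Zp$ over $\Lambda$ \cite{La} computes the continuous cohomology $H^q(H, V^i \otimes W)$ by a bounded complex of $A$-modules, each a finite sum of copies of $V^i \otimes E$. The total Koszul complex of this complex is therefore exact. The groups $H^q(H, V^i \otimes W)$ are finite-dimensional, by admissibility. If one had nonzero localisation at $\mathfrak{u}$, then for the least such $q$ its nonzero subspace killed by $\mathfrak{u}$ would survive in the total Koszul cohomology. So all these localisations vanish.

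Pulling back to a smaller level is injective, so we may assume that $K_\p = H$ and that $K^{(\p)} H$ is neat. Emerton's Hecke-equivariant spectral sequence \cite[Theorem 2.1.5 and \S 2.2]{Em06}
\[ H^q(H, V^i \otimes W) \Longrightarrow H^{q+i}(Y(K^{(\p)} H), \mathcal{V}_W) \]
now shows that the right side has zero localisation at $\mathfrak{u}$. This contradicts the choice of $\lambda$.
\end{proof}

\subsection{Groups compact at infinity}

\begin{theorem}\label{thm:definite}
Suppose $\GG \neq 1$ and $\GG(F \otimes \mathbb{R})$ is compact. Then every eigensystem of $M^0$, and in particular every cohomological eigensystem, lies on one of the families of theorem \ref{thm:main} with $\delta(R_j) = d - f(\MM_j) \geq 1$.
\end{theorem}

\begin{proof}
The sets $Y(K)$ are finite, so $V^i = 0$ for $i > 0$. The group $\GG(F)$ is discrete in $\GG(\mathbb{A}_f)$ and $H$ is torsion-free, so $\GG(F)$ meets each conjugate of $K^{(\p)} H$ trivially. Hence $H$ acts freely on $\GG(F) \backslash \GG(\mathbb{A}_f) / K^{(\p)}$, with finitely many orbits. So $M^0$ is free over $\Lambda$, and $M^0[1/p]$ is pure of dimension $d$. By theorem \ref{thm:main}(3), it remains to show that $\dim M^0_\lambda < d$ for every $\lambda$.

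Suppose instead that $M^0_\lambda$ has positive rank over $\Lambda_E$. Let $H_n$ be the congruence filtration of $H$ in a faithful representation, and put $Y_n = Y(K^{(\p)} H_n)$. By Harris's theorem \cite[Theorem 2.1]{CE}, an admissible representation whose dual has rank $r$ has $H_n$-invariants of dimension $(r + o(1))[H : H_n]$. So there is $\varepsilon > 0$ such that, for large $n$, the $\lambda$-eigenspace in the functions on $Y_n$ has dimension at least $\varepsilon |Y_n|$. We transfer this statement to complex-valued functions by an embedding $E \hookrightarrow \mathbb{C}$.

Choose a place $v$ contributing to $\HH^{\rm sph}$ at which $\GG$ is split, and write $K_v$ for the level at $v$. Let $g \in \GG(F_v) \smallsetminus K_v$, and let $x_1, \dots, x_h \in \GG(\mathbb{A}_f)$ represent the $H$-orbits above. A nonzero diagonal entry of the operator $[K_v g K_v]$ on $Y_n$ gives an element
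\[ \gamma \in \GG(F) \cap x_l \left( K^{(\p)} g K^{(\p)} \times H_n \right) x_l^{-1} \]
for some $l$. These intersections are finite and decrease with $n$. An element lying in all of them would be trivial at $\p$, hence equal to $1$, which is impossible as $g \notin K_v$. So the operator has trace zero for large $n$.

It follows that any element $\phi$ of the complex spherical Hecke algebra at $v$ has trace $\phi(1) |Y_n|$ for large $n$. Apply this to $\phi^* * \phi$, whose trace is the squared Hilbert--Schmidt norm of the operator $\phi$. We obtain
\[ \varepsilon\, |\lambda(\phi)|^2 \leq \|\phi\|^2_{L^2(\GG(F_v))}. \]
Thus the zonal spherical function attached to $\lambda$ is square-integrable, and $\lambda$ is an atom of the spherical Plancherel measure. But for a nontrivial split group this measure is given by a density on a compact torus of positive dimension \cite{Ma}, so it has no atoms.
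\end{proof}

\begin{remarks}
\begin{enumerate}
\item For definite groups, the families are expected to have the dimension of a Borel subgroup of $\operatorname{Res}_{F_\p/\Qp} \GG$ over $\Qpbar$ \cite{Em14}. For the families of theorem \ref{thm:definite}, this is equivalent to $f(\MM_j)$ being the dimension of the flag variety. We do not determine either number.
\item Zariski density in corollary \ref{cor:classical} refers to the scheme $\Spec R$. We do not claim that classical points accumulate $p$-adically, and we do not construct a map from the families to a weight space. Our results also concern only $\tilde H^i \otimes \Qp$, and not the $p$-power torsion in $\tilde H^i$.
\end{enumerate}
\end{remarks}

\end{document}
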